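\documentclass[a4paper,10pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\renewcommand{\thesection}{\Roman{section}}
\numberwithin{equation}{section}
\newtheorem{expI}{Expectation}
\newtheorem{thmI}[expI]{Theorem}
\newtheorem{corI}[expI]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newcommand{\Z}{\mathbf{Z}}\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Zp}{\Z_p}\newcommand{\Qp}{\Q_p}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}\newcommand{\DD}{\mathbb{D}}
\newcommand{\sh}{\mathsf{h}}\newcommand{\se}{\mathsf{e}}\newcommand{\sff}{\mathsf{f}}
\newcommand{\fn}{\mathfrak{n}}\newcommand{\fp}{\mathfrak{p}}
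\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}
\newcommand{\ad}{\operatorname{ad}}\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sym}{\operatorname{Sym}}\newcommand{\diag}{\operatorname{diag}}

\title{$p$-adic exponents, crystalline points and the scarcity\\ of genuine Bianchi modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix an imaginary quadratic field and a level. By a theorem of Fu there are $O(k)$ Bianchi eigenforms of weight $(k,k)$, and base change shows that this is sharp. The remaining, genuine, forms are expected to be finite in number. We prove that for every $\varepsilon>0$ there are at most $k^\varepsilon$ genuine eigenforms of weight $(k,k)$, for all $k$ outside a set of density zero. To a family of two-dimensional local Galois representations we attach a multivalued function, its exponent, which is an integer of size $O(k)$ at a crystalline point of weight $k$. We show that essentially different families have algebraically independent exponents, and then count integer points.
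\end{abstract}

\setcounter{tocdepth}{2}
{\footnotesize\tableofcontents}

\section*{Introduction}

Let $E$ be an imaginary quadratic field with non-trivial automorphism $\sigma$, and let $\fn\subset\cO_E$ be a non-zero ideal. Write $\cF_k(\fn)$ for the set of cuspidal automorphic representations of $\GL_2(\mathbf A_E)$ of conductor dividing $\fn$ and weight $(k,k)$, that is, cohomological for $\Sym^k\otimes\overline{\Sym}{}^k$. We call $\pi$ \emph{genuine} if $\pi^\sigma$ is not a twist of $\pi$. By \cite{LR}, a form that is not genuine is a twist of a base change from $\Q$, or has complex multiplication.

This distinction governs $p$-adic variation. Base-change forms move in families with dense classical points, and Barrera Salazar and Williams interpolate their $p$-adic $L$-functions over these families \cite{BW18,BSW}. As discussed in \cite[\S I.7]{BSW}, genuine forms should be too rare for such families to exist.

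\begin{expI}\label{exp}
\begin{enumerate}
\item For fixed $\fn$, there are only finitely many genuine forms without complex multiplication \textup{(\cite{Mar}, following the computations of \cite{FGT}; see also \cite{RS,RT})}.
\item A $p$-adic family with dense classical points is a twisted base change or has complex multiplication \textup{(Calegari--Mazur \cite{CM})}.
\end{enumerate}
\end{expI}

Part (2) has been checked for particular Hida families \cite{CM,Ser}. For the size of $\cF_k(\fn)$, the trivial bound $k^2$ was improved to $k^2/\log k$ by Finis--Grunewald--Tirao \cite{FGT}, to $k^{5/3+\varepsilon}$ by Marshall \cite{Mar}, to $k^{3/2+\varepsilon}$ by Hu \cite{Hu}, and to $k$ by Fu \cite{Fu}. These results count all forms, so base change prevents any further improvement. We know of no better bound than Fu's in the literature for the genuine forms. Our main result removes the remaining power of $k$.

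\begin{thmI}\label{main}
Let $\varepsilon>0$. For all $k$ outside a set of natural density zero, $\cF_k(\fn)$ contains at most $k^\varepsilon$ genuine representations.
\end{thmI}

There are no hypotheses on $E$, on $\fn$, on slopes or on residual representations.

\begin{corI}
The following hold for all $k$ outside a set of density zero.
\begin{enumerate}
\item Twisted base changes and CM forms span a subspace of codimension $O(k^\varepsilon)$ in the cusp forms of level $\fn$ and weight $(k,k)$.
\item The Hecke field of a genuine $\pi\in\cF_k(\fn)$ has degree at most $k^\varepsilon$.
\item Take a quaternion algebra over $E$ that is ramified at a prime $\mathfrak l$ and split at $\mathfrak l^\sigma$, and a level prime to $\mathfrak l^\sigma$. The first cohomology of the associated compact hyperbolic $3$-orbifold, with coefficients in $\Sym^k\otimes\overline{\Sym}{}^k$, has dimension $O(k^\varepsilon)$.
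\end{enumerate}
\end{corI}

Indeed, each $\pi$ occurs with bounded multiplicity, Galois conjugates of genuine forms are genuine, and the Jacquet--Langlands transfers arising in (3) are all genuine. We do not prove Expectation \ref{exp} itself: Theorem \ref{main} allows exceptional weights, and allows a bounded number of genuine forms in every weight.

\medskip

We outline the proof. Let $p=\fp\bar\fp$ be a large split prime. Completed cohomology places the local Galois representations of our forms at $\fp$ and $\bar\fp$ on finitely many rigid analytic surfaces (\S\ref{s3}). Fixing the weight cuts out a curve, and we must count the points on it at which two given families are both crystalline. In \S\ref{s1} we attach to each family an \emph{exponent} $\nu$, using the connection on its $(\varphi,\Gamma)$-module. At a crystalline point of weight $k$ this is an integer of size $O(k)$. It is not an analytic function, but its singularities are exponentially small, and it is quasi-analytic. In \S\ref{s2} we compute these singularities by means of a hypergeometric equation, and find that they determine the adjoint representation on $\mathrm{Gal}(\overline\Q_p/\Qp(\mu_{p^\infty}))$. So essentially different families have algebraically independent exponents. We are then counting integer points on a transcendental curve, and the outcome is a purely local result, Theorem \ref{local}.

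Several of the ideas are borrowed. The counting is the determinant method of Bombieri--Pila \cite{BP}, and pairing it with a functional transcendence theorem follows the pattern of Pila--Zannier. Exponents of a single $p$-adic differential equation are due to Christol--Mebkhout and Dwork; see \cite[Ch.~13]{Ked}. Our normal forms imitate the removal of resonances by Moser--P\"oschel and Eliasson \cite{Eli}. Deducing quasi-analyticity from fast rational approximation goes back to Bernstein and Gonchar. The use of \cite{AW} in this problem is due to Fu.

\section{Exponents in families}\label{s1}

\subsection{Set-up}

In \S\S\ref{s1}--\ref{s2} we assume $p>10^4$, and normalise $v(p)=1$. Let $G=\mathrm{Gal}(\overline\Q_p/\Qp)$, and let $H$ be the kernel of the cyclotomic character. Affinoids are defined over a finite extension of $\Qp$, which we enlarge freely. We view them as Berkovich spaces over $\mathbf C_p$, and call their $\mathbf C_p$-points \emph{classical}. The letters $C,c$ denote positive constants that may depend on the family, but not on $h,t$ or $k$. The usual absolute value of an integer is $|n|_\infty$.

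Suppose $g$ is analytic and bounded by $1$ on the closed unit disc. Suppose also that $|g|\le\tau$ at $r$ points of a subdisc $\DD$ of radius $\rho$, with mutual distances at least $\delta$. Lagrange interpolation gives
\begin{equation}\label{interp}
|g|\le\max(\rho^r,\tau\delta^{-r})\quad\text{on }\DD.
\end{equation}

\subsection{The connection attached to a family}

Let $V$ be a rank two family of representations of $G$, with constant determinant, over a smooth affinoid $Y$. Its $(\varphi,\Gamma)$-module $\mathbf D$ lives on $Y\times\{0<v(T)\le r_0\}$ for some $r_0$ \cite[\S2.2]{KPX}. Differentiating the action of $\Gamma$ gives a connection with logarithmic poles at the points $T=\zeta-1$, for $\zeta\in\mu_{p^\infty}$, whose residues are the Sen operator. We first descend $\mathbf D$ to an annulus containing a single pole.

Let $z$ be the Lubin--Tate coordinate with $\varphi(z)=z^p+pz$, and put $u=-z^{p-1}/p$. Then
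\[
\varphi(u)=p^{p-1}u(1-u)^{p-1}.
\]
Let $\cA(b)=\{b\le v(u)\le p-1-b\}$. It is the image under $\varphi$ of $\cA'(b)=\{b\le -p\,v(u)\le p-1-b\}$. Let $\Sigma(b)$ be the smallest annulus containing both. Put $\theta=u\,d/du$ and $a=(p-1)/10$.

\begin{definition}
A \emph{Frobenius connection} over $Y$ is a free rank two module $M$ on $Y\times\Sigma(1)$, with a connection in $u$ whose only pole is a logarithmic one at $u=1$, and a horizontal isomorphism $F:\varphi^*(M|_{\cA(1)})\cong M|_{\cA'(1)}$.
\end{definition}

\begin{proposition}\label{descent}
Let $Z\subset Y$ be a set of points at which $V$ is crystalline, and let $y$ lie in its closure. Then $y$ has an affinoid neighbourhood $U$ for which one of the following holds.
\begin{enumerate}
\item $Z\cap U$ lies in a nowhere dense Zariski-closed subset.
\item For some $n$, the restriction of $\mathbf D$ to $U\times\varphi^{-n}\Sigma(1)$ is the pullback of a Frobenius connection $M$, and $M_y$ satisfies the Robba condition on $\cA(1)$.
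\end{enumerate}
\end{proposition}

\begin{proof}
Fix $n$ large. The $T$-annulus $\varphi^{-n}\Sigma(1)$ is a Galois cover of $\Sigma(1)$ with group $\mu_{p^n}\rtimes\mu_{p-1}$, where $\zeta\in\mu_{p^n}$ acts by $1+T\mapsto\zeta(1+T)$. The subgroup $\mu_{p-1}\subset\Gamma$ already acts on $\mathbf D$. At a point of $Z$, the module $\mathbf D$ is spanned by a basis of $\mathbf D_{\rm cris}$ multiplied by powers of $\log(1+T)$. This holds near the boundary by \cite{Ber}, and hence on the whole annulus by applying $\varphi$. So at such a point $\mu_{p^n}$ acts on $\mathbf D$, fixing $\mathbf D_{\rm cris}$. On the two end annuli, above $\cA(1)$ and $\cA'(1)$, this action is the Taylor series of the connection.

On the end annuli the connection is trivial at points of $Z$. The Dwork--Robba bounds on its Taylor coefficients \cite[\S18.2]{Ked} depend only on the norm of a connection matrix, so they persist at $y$. Thus the generic radius of convergence at $y$ is $|T|$. By semicontinuity of spectral radii it exceeds every $|\zeta-1|$ on a connected neighbourhood $U$, over which we may take $\mathbf D$ to be free.

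Each $\zeta$ now gives two matrices of Laurent series over $\cO(U)$, one for each end annulus. They agree at points of $Z$. Unless (1) holds they are equal, and so converge on the whole annulus. The group law and compatibility with $\varphi$ follow by density, and $\mathbf D$ descends. The Robba condition for $M_y$ follows from the Dwork--Robba bounds as before.
\end{proof}

From now on we are in case (2). Note that $\det M$ is constant on $Y$. We use the following dictionary \cite{Ber,Ked2}.
\begin{itemize}
\item $V_y$ is de Rham exactly when $M_y$ has a basis of horizontal sections meromorphic at $u=1$.
\item If $V_y$ is crystalline, then $\mathbf D_{\rm cris}$ is the space of meromorphic horizontal sections on $\Sigma(1)$. Its Frobenius is $F$, and it is filtered by order of vanishing at $u=1$.
\item The restriction of $(\ad M_y,F)$ to $\Sigma(a)$ determines the $\varphi$-module $\ad\mathbf D_y$, and hence determines $\ad V_y|_H$.
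\end{itemize}

\subsection{Normal forms}

We work projectively. Connection matrices $A$ for $\theta$ are traceless, and a gauge $P\in\GL_2$ sends $A$ to the traceless part of $P^{-1}AP+P^{-1}\theta P$. Let $\sh=\diag(-1,1)$, and let $\se,\sff$ be the upper and lower elementary matrices. For $n,l\in\Z$, the operator $\theta+\frac n2\ad\sh$ acts as $l$ on
\[
\mathfrak g_{n,l}=\langle u^l\sh,\ u^{l+n}\se,\ u^{l-n}\sff\rangle .
\]
We consider connection matrices
\begin{equation}\label{form}
\tfrac n2\sh+B+R,\qquad B=\tfrac{\lambda-n}2\sh+b^+u^n\se+b^-u^{-n}\sff\in\mathfrak g_{n,0},
\end{equation}
with $R$ small. The \emph{discriminant} is $\Delta=(\lambda-n)^2+4b^+b^-$. The eigenvalues of $\ad B$ are $0$ and $\pm s$, where $s=\sqrt\Delta$. We use two operations.

\smallskip\emph{Diagonalisation.} If $s\ne0$, an eigenprojector of $B$ has the shape $\left(\begin{smallmatrix}\alpha&\beta u^n\\ \beta' u^{-n}&1-\alpha\end{smallmatrix}\right)$, and has norm at most $|B|/|s|$. At a given point, one of the two projectors has $|\alpha|\ge1$. The gauge $\left(\begin{smallmatrix}\alpha&-\beta u^n\\ \beta' u^{-n}&\alpha\end{smallmatrix}\right)$, of determinant $\alpha$, then replaces $B$ by $\frac s2\sh$, for a suitable choice of $s$. It is close to $1$ if the off-diagonal part of $B$ is much smaller than $s$.

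\smallskip\emph{Elimination.} Split the traceless matrices into closed spans of monomials $\mathfrak k\oplus\mathfrak m$, both stable under $\nabla_0=\theta+\ad(\frac n2\sh+B)$. Suppose that on each circle $\nabla_0^{-1}$ has norm at most $N$ on $\mathfrak m$, and that $N|R|\le|p|^2$. Then a gauge $\exp X$, with $X\in\mathfrak m$ and $|X|\le N|R|$, replaces $R$ by an element of $\mathfrak k$ of no larger norm, on each circle. Indeed, the equation for $X'=\nabla_0X$ is $X'=-\mathrm{pr}_{\mathfrak m}(R+\text{higher terms})$, and the right side is a contraction of the ball $|X'|\le|R|$.

\begin{construction}\label{step}
Suppose that on $\cA(b)$ we have $|B|\le N_0$ and $|R|\le(N_0p^{h+2})^{-10}$, where $N_0\geq 1$, and that $|n|_\infty<p^{h+1}/2$.

(i) Suppose $|s-j|\le|p|^{h+1}$ with $j\in\Z$. If $p^{h+1}\nmid j$, diagonalise, and replace $n$ by the least absolute residue of $n+j$ modulo $p^{h+1}$. In either case we now have $|\Delta|\le|p|^{2h+2}$. For $p^{h+1}\nmid l$, the operator $l+\ad B$ on $\mathfrak g_{n,l}$ has inverse of norm at most $N_0^2p^{3h}$. Eliminate these blocks, and absorb the block $l=0$ into $B$. Every power of $u$ in the new $R$ has exponent at least $p^{h+1}/2$ in absolute value. Hence $|R|\le|p|^{(b'-b)p^{h+1}/2}$ on $\cA(b')$, for $b'>b$.

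(ii) Suppose $s$ has distance at least $|p|^{h+2}$ from $\Zp$. Diagonalise, and eliminate all off-diagonal terms. The matrix becomes $\frac12\psi(u)\sh$. The constant term $\nu$ of $\psi$ is close to $n+s$, and does not lie in $\Zp$.
\end{construction}

We call the output of (i) a \emph{form of level $h+1$}. We call $\nu$ in (ii) the \emph{exponent}. As $\nu\notin\Z$, the horizontal sections of the adjoint connection are the multiples of $\sh$. So $\nu$ is well defined up to sign and addition of integers. Put
\[
\tau_h=|p|^{p^h}.
\]

\begin{proposition}\label{tower}
After shrinking $Y$ about $y$, there are affinoid subdomains $Y=U_{h_0}\supset U_{h_0+1}\supset\cdots$ and functions $\Delta_h=s_h^2\in\cO(U_h)$ with the following properties. Write $\cS=\bigcap U_h$, and call this the \emph{spectrum}.
\begin{enumerate}
\item Locally on $U_h$, a gauge with $|P^{\pm1}|\le p^{Ch^2}$ on $\cA(4)$ gives a form of level $h$ with discriminant $\Delta_h$. On $\cA(a)$ we have $|R|\le\tau_h^{10}$.
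\item $U_{h+1}$ is the locus where $|s_h-ip^h|\le|p|^{h+1}$, for a choice of $s_h$ and an integer $0\le i<p/2$, called the \emph{digit} at level $h$. There $\Delta_{h+1}=(s_h-ip^h)^2+O(\tau_h^2)$.
\item Outside $\cS$ the exponent is defined and locally analytic. On $U_h\smallsetminus\cS$ it is $\pm s_h+O(\tau_h)$, up to an integer.
\item Let $x\in U_h$ lie in a unit polydisc in $Y$. The polydisc of radius $|p|^{2h}$ about $x$ lies in $U_h$, with the same digits below level $h$. The gauges above can be chosen analytic on the polydisc of radius $|p|^{Ch^2}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $M_y$ satisfies the Robba condition, it has an exponent in the sense of \cite[\S13.5]{Ked}. This means that for large $h$ there is a basis over $\cA(2)$, given by a gauge with $|P^{\pm1}|\le p^{Ch}$, on which the horizontal action of $\mu_{p^h}$ (by $u\mapsto\zeta u$) is diagonal. In this basis the connection matrix involves only the blocks $\mathfrak g_{n,l}$ with $p^h\mid l$, for some $|n|_\infty<p^h/2$. So Construction \ref{step} applies on $\cA(3)$, with $N_0=p^{Ch}$. Case (ii) cannot occur at $y$, because a rank one connection satisfying the Robba condition has constant term in $\Zp$. Approximating $P$, we find that case (i) applies on a neighbourhood of $y$. This gives a form of level $h_0=h+1$.

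Now repeat the construction, increasing $b$ by $h^{-2}$ at level $h$. Each $R$ satisfies the hypothesis of the next step. The only choice is the ordering of the eigenlines. Changing it conjugates by an antidiagonal matrix that commutes with $\theta+\frac n2\sh$, and all later steps are equivariant for this. So the local discriminants glue. The estimates in (1)--(3) are those of the two operations.

For (4) use induction and the Schwarz lemma. Shrinking a polydisc by $|p|^2$ makes $\Delta_h$ constant modulo $p^{2h+2}$. Shrinking it by $(N_0p^{h+3})^{-1}$ makes the function $\alpha$ invertible.
\end{proof}

By (2), at a point of $\cS$ the value $s_h$ is within $\tau_h$ of an element of $\Zp$. At crystalline points much more is true.

\begin{lemma}\label{integer}
Suppose $V_x$ is crystalline, with Hodge--Tate weights differing by $k\ge1$. Then $x\in\cS$, and its digits vanish when $p^h>Ck$. Each $s_h(x)$ is within $\tau_h$ of an integer of size at most $Ck$.
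\end{lemma}

\begin{proof}
The connection is trivial on $\cA(1)$, so $x\in\cS$. Let $e\in\mathbf D_{\rm cris}$ be a Frobenius eigenvector. Its slope and its order at $u=1$ are $O(k)$. Let $\ell(r)$ be the logarithm of the norm of the holomorphic section $(u-1)^{Ck}e$ on $v(u)=r$. Then $\ell$ is convex. For $r$ in the range of $\cA'(1)$ we have $\ell(r')=\ell(r)+O(k)$, where $r'=pr+p-1\ge r+1$. For $r_1<r_2$ in this range, convexity gives
\[
\ell(r_2)-\ell(r_1)\le Ck,\qquad \ell(r_2')-\ell(r_1')\ge-Ck .
\]
These two differences agree up to $O(k)$. So $\log|e|$ varies by $O(k)$ on $\cA(1)$.

Dividing $e\otimes e$ by a horizontal generator of $\det M$ gives a nilpotent horizontal section $X$ of the adjoint connection. In a form of level $h$, the function $\log|X|$ varies by $O(k+h^2)$ on $\cA(a)$. The equation $\nabla_0X=-[R,X]$ shows that on every circle the dominant monomials of $X$ lie in blocks with $p^h\mid l$. As $X$ is nilpotent, one of them is off-diagonal, so its exponent is $\pm n$ modulo $p^h$. Thus every slope of the convex function $\log|X|$ has size at least $|n|_\infty$, and $|n|_\infty\le C(k+h^2)$.

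A non-zero digit at level $h$ produces $|n|_\infty>p^h/2$ at level $h+1$. So the digits vanish when $p^h>Ck$. The last assertion follows from Proposition \ref{tower}(2) by descending induction.
\end{proof}

\subsection{The spectrum along a curve}\label{pieces}

\begin{lemma}\label{spread}
Let $\cC\subset Y$ be a smooth connected affinoid curve. Either $\cC\subset\cS$, or $\cC\cap\cS$ consists of classical points.
\end{lemma}

\begin{proof}
The non-classical points of $\cC$ form a connected set, and $\cS$ is closed. So it suffices to show that $\cS$ contains a neighbourhood of any non-classical $\xi\in\cC\cap\cS$. For large $h$, choose a neighbourhood inside $U_h$ that is a disc, an annulus, or an affinoid with Shilov boundary $\{\xi\}$ with finitely many annuli attached. There is a constant $c_h$ with $|\Delta_h-c_h|_\xi\le\tau_h$. Move each boundary point a fraction $h^{-2}$ of the way towards $\xi$. By convexity, $|\Delta_h-c_h|\le\tau_h^{1/h^2}$ on the smaller neighbourhood, which therefore lies in $U_{h+1}$. Repeat, noting that $\sum h^{-2}$ converges.
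\end{proof}

We call $\cC$ \emph{degenerate} if $\cC\subset\cS$. Let $\DD$ be a non-degenerate closed unit disc. Its Gauss point lies outside some $U_{h_1}$. For $h\ge h_1$, the set $U_h\cap\DD$ is then a finite union of closed discs, called the \emph{pieces of level $h$}. Each is mapped onto $\{|\Delta|\le|p|^{2h}\}$ by $\Delta_h$, with some degree. By Proposition \ref{tower}(2), appending a zero digit preserves the total degree, and appending one of the $(p-1)/2$ other digits doubles it. This has three consequences.

\begin{enumerate}
\item[(P1)] The pieces with a given string of digits, $r$ of them non-zero, have total degree at most $C2^r$.
\item[(P2)] The pieces of level $h'$ in a piece of level $h$ have total degree at most $C2^hp^{h'-h}$.
\item[(P3)] For large $h$, the derivative of $\Delta_h$ has at most $5^h$ zeros on each piece of level $h+1$.
\end{enumerate}

For (P3), let $m$ be the degree on the ambient piece of level $h$. The smaller piece has relative radius at most $|p|^{1/m}$. The radius times the norm of $\Delta_h'$ is at least $|p|^{2h+2}/m$ on the smaller piece, and at most $|p|^{2h}$ on the larger. Now apply Jensen's formula. The same lower bound for $\Delta_h'$, at the Gauss point of a piece, shows that
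\begin{equation}\label{nonconst}
\text{$\nu$ is non-constant on any non-degenerate disc that meets $\cS$.}
\end{equation}
The constants in (P1)--(P3) are uniform when $\DD$ is moved slightly inside a bidisc.

\subsection{Quasi-analyticity}

Now take two Frobenius connections $M_1,M_2$, with exponents $\nu_i$ and spectra $\cS_i$. Let $\DD$ be a unit disc, parallel to an axis in a bidisc in $Y$, and non-degenerate for both. Let $\partial$ be either of the two coordinate derivations. The functions $q_i=(\partial\nu_i)^2$ are single-valued and analytic off the spectra. Let $f$ be a polynomial in $q_1,q_2$ and their derivatives along $\DD$. Let $f^{(h)}$ be the same expression with $q_i$ replaced by $q_i^{(h)}=(\partial\Delta_{i,h})^2/4\Delta_{i,h}$.

\begin{lemma}\label{quasi}
Let $\xi$ be the Gauss point of a subdisc of $\DD$ of radius $|p|^t$, for an integer $t\ge1$.
\begin{enumerate}
\item If $\xi\in U_{1,h}\cap U_{2,h}$ and $Ct2^h\le p^h$, then $|f-f^{(h)}|_\xi\le\tau_hp^{Ct2^h}$.
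\item Suppose $f$ is not identically zero on $\DD$. Every classical point of $\DD$ lies in a disc $\DD_0$ such that $|f|_\xi\ge|p|^{C3^t}$ for all such $\xi$ in $\DD_0$. The same bound holds on all sufficiently close parallel discs.
\end{enumerate}
\end{lemma}

\begin{proof}
Drop the index $i$. If $\xi\in U_h$, then (P1) gives $|\Delta_h|_\xi\ge|p|^{Ct2^h}$. Apply Cauchy's estimates to Proposition \ref{tower}(2),(3), and sum over the levels from $h$ to the one at which $\xi$ leaves the tower. We obtain
\begin{equation}\label{qest}
|q-q^{(h)}|_\xi\le\tau_hp^{Ct2^h},\qquad |q|_\xi\le p^{Ct2^h}.
\end{equation}
This gives (1). The second inequality also holds if $\xi\notin U_h$.

Next we approximate $q$ on all of $\DD$. Remove from each piece of level $h$ the finitely many open residue discs that meet $U_{h+1}$. The function $q$ is analytic on the remaining affinoid, so has a Mittag-Leffler decomposition. At each hole, replace its principal part by that of $q^{(h)}$, and call the result $\tilde q_h$. This is meromorphic on $\DD$, with poles bounded by the zeros of $\Delta_h$. The change in a principal part is at most the norm of $q-q^{(h)}$ at the Gauss point of the piece. On the piece, $\tilde q_h-q^{(h)}$ is analytic and obeys the same bound. Hence the first inequality in \eqref{qest} holds for $\tilde q_h$ at \emph{every} $\xi$. The corresponding function $\tilde f_h$ approximates $f$ in the same way.

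Let $\DD_0^+$ be the disc containing $\DD_0$ with $p$ times the radius. By (P2), if $\DD_0$ is small enough then $\tilde f_h$ has at most $p^{h-1}/40$ poles in $\DD_0^+$ for all large $h$. The complement of the spectra in $\DD$ is connected, so $f$ is non-zero at the Gauss point of $\DD_0$.

Follow a nested chain of discs down from $\DD_0$, and let $\Lambda_t$ be the valuation of $f$ at radius $|p|^t$. We show by induction that $\Lambda_t\le\Lambda:=C_13^t$, for a large constant $C_1$. Choose $h$ with $10\Lambda\le p^h<10p\Lambda$. Then $C(t+1)2^h\le\Lambda/4$. So $\tilde f_h$ has valuation at least $-\Lambda/4$ at step $t-1$, and valuation $\Lambda_t$ at step $t$, and it has at most $\Lambda/4$ poles. By the three circles inequality, its valuation at step $t+1$ is at most $2\Lambda+\Lambda/4+\Lambda/4<3\Lambda$. The difference $f-\tilde f_h$ has valuation at least $9\Lambda$ there, so $\Lambda_{t+1}<3\Lambda$. All the constants persist on nearby parallel discs.
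\end{proof}

\section{Counting crystalline points}\label{s2}

\subsection{Statement}

Let $Y$ be a smooth affinoid of dimension at most two, and let $\kappa\in\cO(Y)$. Let $V_1,V_2$ be rank two families of representations of $G$ over $Y$. Assume that their determinants are constant and agree on inertia, and that for each the difference of the Sen weights is $\pm\kappa$.

\begin{theorem}\label{local}
Let $\varepsilon>0$, and let $p$ be sufficiently large in terms of $\varepsilon$ alone. For $k\ge1$, let $Z_k$ be the set of rigid points $y\in\kappa^{-1}(k)$ such that:
\begin{enumerate}
\item[(a)] each $V_{i,y}$ is absolutely irreducible and crystalline, and the ratio of its Frobenius eigenvalues is not $p^{\pm1}$;
\item[(b)] for each $i$, the point $y$ is isolated in the locus of $\kappa^{-1}(k)$ where $V_i$ is crystalline;
\item[(c)] the characters of $\ad V_{1,y}$ and $\ad V_{2,y}$ differ on $H$.
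\end{enumerate}
Then $\#Z_k\le k^\varepsilon$ for all $k$ outside a set of density zero.
\end{theorem}

We begin with some reductions. Let $Z=\bigcup Z_k$. A curve contains $O(1)$ points of $Z_k$ for all but finitely many $k$. By Propositions \ref{descent} and \ref{tower} and compactness, we may therefore assume that $Y$ is a connected surface, that $\kappa$ is non-constant, and that the constructions of \S\ref{s1} apply to both $V_i$ on all of $Y$.

Call $\kappa_0\in\Zp$ \emph{good} if $\#Z_k\ll k^{0.6\varepsilon}$ for all $k$ in a $p$-adic neighbourhood of $\kappa_0$. It suffices to show that almost every $\kappa_0$ is good. For then the other points form a compact null set, which lies in a finite union of residue classes of arbitrarily small density.

The function $\kappa$ has finitely many critical values. By Kiehl's tubular neighbourhood theorem, any other value lies in a disc $D$ whose preimage is covered by finitely many products $\cC\times D$, with $\cC$ a smooth geometrically connected curve. So we assume that $Y=\cC\times D$, and that $Z$ is non-empty. We write $\cC_\kappa$ for the fibres, and $\partial$ for differentiation in a local coordinate on $\cC$.

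\subsection{Degenerate fibres}

\begin{proposition}\label{degenerate}
For each $i$, the set of $\kappa\in D\cap\Zp$ such that $\cC_\kappa\subset\cS_i$ has measure zero.
\end{proposition}

\begin{proof}
Drop the index $i$, and suppose that this set has a density point $\kappa_0$. We first show that $q=(\partial\nu)^2$ vanishes on any non-degenerate disc $D\times\{x\}$.

Let $t$ be large and $h=\lfloor t/2\rfloor$. The function $\partial\Delta_h$ is analytic, and bounded by $p^t$, on the disc of relative radius $|p|^t$ about $\kappa_0$. On a degenerate fibre $\Delta_h$ is within $\tau_h$ of a constant, so there $\partial\Delta_h=O(\tau_h)$. We can find $4^t$ such fibres within relative distance $|p|^{t+1}$ of $\kappa_0$, at mutual distances at least $|p|^{3t}$. By \eqref{interp} and Lemma \ref{quasi}(1), $q$ has valuation at least $4^t$ at radius $|p|^{t+1}$. Lemma \ref{quasi}(2) now forces $q=0$.

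So $\partial\nu=0$ outside $\cS$. By \eqref{nonconst}, every fibre that meets $\cS$ is degenerate. This applies to the fibre $\cC_k$ through a point $y\in Z_k$. We shall contradict (b).

The digits on $\cC_k$ are those of $y$, so are eventually zero. Hence the gauges converge on a disc about $y$ in $\cC_k$, and give \eqref{form} with $R=0$ and $\Delta=0$. Apply the gauge $\diag(u^n,1)$. Both $\det M$ and $M_y$ are trivial connections, so after shrinking the disc we can also remove the scalar part. We obtain a basis of $M$ on $\cA(a)$ in which the connection is $\theta+N(x)$, with $N(x)$ nilpotent and independent of $u$.

Suppose the monodromy at $u=1$ is trivial for infinitely many $x$. Then $V$ is de Rham on the whole disc, and $\mathbf D_{\rm pst}$ varies in a locally free family \cite[Thms.~B, C]{BC}. The inertial type is locally constant, and by (a) the monodromy operator vanishes near $y$. So $V$ is crystalline near $y$ on $\cC_k$, contradicting (b).

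Otherwise, take $x$ with non-trivial monodromy at $u=1$. Use our basis to extend $M_x$ to $u=0$, and its image under $F$ to extend it to $u=\infty$. This gives a logarithmic connection on $\mathbf P^1$, which is algebraic by GAGA. Over $\mathbf C$, its local monodromies are three unipotent matrices with product $1$. Such matrices have a common fixed vector. So there is a meromorphic horizontal section. At $u=1$ its order is the larger local exponent $j$. Moreover $N(x)\ne0$, so this section spans $\ker N(x)$ on $\cA(a)$, and spans $F(\ker N(x))$ on $\cA'(a)$.

Let $e(x)$ be a nowhere vanishing analytic generator of $\ker N$. We have shown that the Laurent expansions of $(u-1)^{-j}e(x)$ on $\cA(a)$ and of $(u-1)^{-j}F(e(x))$ on $\cA'(a)$ are proportional for infinitely many $x$. This is a Zariski-closed condition, so it holds at $y$. Thus the Hodge line in $\mathbf D_{\rm cris}(V_y)$ is stable under Frobenius. By weak admissibility $V_y$ is reducible, contradicting (a).
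\end{proof}

\subsection{The size of a resonance}

Fix a fibre $\cC_\kappa$ with $\kappa\in\Zp$ \emph{Diophantine}, meaning that $|\kappa-n|\ge c(1+|n|_\infty)^{-2}$ for all $n\in\Z$. The next lemma computes the product $b^+b^-$ in \eqref{form}, and shows that it remembers the Frobenius structure.

\begin{lemma}\label{gap}
Let $x_*\in\cC_\kappa$ be a rigid point. Suppose a gauge $P_*$ on $\cA(a)$ puts $M_{x_*}$ in the form $\frac\nu2\sh$, where $\nu\in\Zp$ and none of $\nu$ and $\kappa\pm(p\pm1)\nu$ is an integer. There is a constant $\gamma\ne0$ with the following properties.
\begin{enumerate}
\item The data $\kappa,\nu,\gamma$ and $\det V|_{\rm inertia}$ determine $\ad V_{x_*}|_H$.
\item Take positive integers $m\to\infty$ converging $p$-adically to $\nu$, and points $x_m\to x_*$ of $\cC_\kappa$. Suppose that gauges converging to $P_*$ put $M_{x_m}$ in the form
\[
\tfrac m2\sh+b^+u^m\se+b^-u^{-m}\sff+R ,
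\]
where the off-diagonal terms are bounded, and $R=O(|p|^{10am})$, on $\cA(a)$. Then
\[
b^+b^-=(\gamma+o(1))\,w_m,\qquad v(w_m)=10am+O(\log m),
\]
where $w_m$ depends only on $m$, $\kappa$ and $\det V|_{\rm inertia}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Cut $\mathbf P^1$ along the circles $v(u)=a$ and $v(u)=-a/p$. Use $M_{x_*}$ on the middle annulus. Glue on trivial bundles over the two discs by means of $P_*$ and $F\varphi(P_*)$, with connection matrices $\frac\nu2\sh$ and $\frac{\theta\varphi(u)}{\varphi(u)}\frac\nu2\sh$. We get a projective logarithmic connection with exponent differences $\nu,\kappa,p\nu$ at $0,1,\infty$. It agrees with $M_{x_*}$ on all of $\Sigma(a)$.

Since $p$ is odd, the parity of this projective bundle is that of the winding number of $\det F$. This depends only on $\det V|_{\rm inertia}$. If it is odd, make the elementary modification at $u=1$ that replaces $\kappa$ by $\kappa+1$, at $x_*$ and at nearby points. This operation is reversible, so we may assume the parity is even and lift to $\SL_2$.

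The connection is irreducible, by the residue theorem and the hypothesis on $\nu$. The bundle is trivial, since a subbundle of positive degree would be horizontal. So the connection is hypergeometric, with matrix
\begin{equation}\label{hyper}
A_0+A_1\frac u{u-1}.
\end{equation}
The matrices $A_0$, $A_1$ and $A_0+A_1$ have eigenvalues $\pm\nu/2$, $\pm\kappa/2$ and $\pm p\nu/2$. Let $G_0,G_\infty$ express the bases over the two discs in the global basis, and put $g_0=G_0(0)$ and $g_\infty=G_\infty(\infty)$. Define
\[
\gamma=(g_0^{-1}A_1g_0)_{12}\cdot(g_\infty^{-1}A_1g_\infty)_{21}.
\]
This is non-zero by irreducibility.

(1) An irreducible traceless pair $(A_0,A_1)$ is determined up to conjugacy by the determinants of $A_0$, $A_1$ and $A_0+A_1$. As $\nu\notin\Z$, the matrices $g_0,g_\infty$ determine $G_0,G_\infty$, and they are themselves determined up to diagonal factors. The Frobenius is $G_\infty\varphi(G_0)^{-1}$, which is unchanged if both are multiplied by the same diagonal matrix. Multiplying $g_\infty$ alone by $\diag(x,1)$ multiplies $\gamma$ by $x$. So $\gamma$ determines the Frobenius projectively, and (1) follows.

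(2) Glue in the same way at $x_m$. On the disc about $0$ use $\frac m2\sh+b^+u^m\se$, and on the disc about $\infty$ use the pullback of $\frac m2\sh+b^-u^{-m}\sff$. The annulus $\cA(a)$ has width $8a$, so the omitted terms are $O(\eta)$ on the gluing circles, where $\eta=|p|^{8am}$.

The gluing matrices converge to those at $x_*$. By Birkhoff factorisation near the identity, the bundles have trivialisations converging to the one at $x_*$. In the global basis, the three connection matrices agree on the circles up to $O(\eta)$. Comparing Laurent expansions, they are all within $O(\eta)$ of \eqref{hyper}, where $A_0,A_1$ now denote the residues at $x_m$. In particular $\det(A_0+A_1)=-(pm/2)^2+O(\eta)$.

Conjugate so that $g_0=1$, and thus $A_0=\frac m2\sh$. Let $\sum y_nu^n$ be the second column of $(1-u)^{-\kappa/2}G_0$, and put $z_n=\diag(n-m,n)y_n$. The matrix $A_1+\kappa/2$ has rank one; write it as $\mathbf v\mathbf w^{t}$. The differential equation for $G_0$ gives $z_0=0$ and
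\[
z_n=z_{n-1}+\mathbf v\,(\mathbf w^ty_{n-1})+\delta_{n,m}\,b^+\tbinom10+O(\eta|p|^{-an}),\qquad 1\le n\le m .
\]
Ignoring the errors, $z_n=c_n\mathbf v$ for $n<m$. Here $c_1$ is the second entry of $\mathbf w$, and
\[
\frac{c_{n+1}}{c_n}=1+\mathbf w^t\diag(n-m,n)^{-1}\mathbf v=\frac{\det\big(n+\frac{\kappa-m}2+A_0+A_1\big)}{n(n-m)} .
\]
The numerators are integral, so the errors grow by at most $Cmp^{2m/(p-1)}$. The first entry of $z_m$ vanishes. Hence
\[
b^+=-(g_0^{-1}A_1g_0)_{12}\,J(m,pm)+O(|p|^{am}),\qquad
J(m,m')=\prod_{n=1}^{m-1}\frac{(n+\frac{\kappa-m}2)^2-(\frac{m'}2)^2}{n(n-m)} .
\]
At infinity we have $\varphi(u)\sim p^{p-1}u^p$, so the resonance occurs in order $pm$. The same computation in the variable $1/u$ gives
\[
p^{1-(p-1)m}\,b^-=\pm(g_\infty^{-1}A_1g_\infty)_{21}\,J(pm,m)+O(|p|^{am}),
\]
with a universal sign. Each $J$ is, up to sign, a product of two binomial coefficients with upper entry $(\kappa+n)/2$, for integers $n=O(m)$. As $\kappa$ is Diophantine, its valuation is $O(\log m)$. Multiplying the two formulas proves (2).
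\end{proof}

\subsection{Algebraic independence of exponents}

\begin{proposition}\label{indep}
Let $\kappa$ be Diophantine, and suppose $\cC_\kappa$ is non-degenerate for both families. Let $\DD\subset\cC_\kappa$ be a disc meeting $\cS_1$ and $\cS_2$. If branches of $\nu_1$ and $\nu_2$ are algebraically dependent over $\mathbf C_p$ on a subdisc of $\DD$, then the characters of $\ad V_1|_H$ and $\ad V_2|_H$ agree on $\cC_\kappa$.
\end{proposition}

\begin{proof}
\emph{Step 1: a disc on which the connections are almost diagonal.} Let $h$ be large. By (P2) and (P3), the functions $\Delta_{i,h}\,\partial\Delta_{i,h}$ have at most $p^{2h}$ zeros on the pieces of level $h+1$. Varying the digits up to level $10h$ gives more than $p^{8h}$ points of $\cS_1$ at mutual distances greater than $|p|^{20h}$. So one of these points $x$ is further than $|p|^{20h}$ from all the zeros.

If $x\in U_{i,h+1}$, it follows that $\Delta_{i,h}(x)$ and $\partial\Delta_{i,h}(x)$ have valuation at most $6^h$. Diagonalise on a disc $\DD'$ about $x$ of radius $|p|^{C6^h}$. The matrix of $M_i$ becomes $\frac{\lambda_i}2\sh+R$, with $v(R)\ge p^h/3h^2$. Here $\lambda_i$ is a similarity (it multiplies all distances by one constant) onto a disc of radius $r_i\ge|p|^{l_0}$, where $l_0=7^h$. If instead $x\notin U_{2,h+1}$, then $\nu_2$ is analytic on $\DD'$.

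\emph{Step 2: a good base point.} Restart Construction \ref{step} from these matrices, at level $l_0$. The terms $b^\pm u^{\pm n}$ created at level $l$ have valuation at least $1000l$. So suppose that every run of zero digits beginning at a level $l$ ends before level $100l$. Then the successive gauges tend rapidly to $1$, and $\lambda_i$ remains a similarity on each piece. A piece of level $l$ has relative radius $|p|^l/r_i$, and contains $p$ pieces of the next level.

Call a point \emph{tame} if, for both families, no run of zeros beginning at a level $l$ reaches level $10l$. For each $l$, this excludes at most $2p^l$ discs of relative radius at most $|p|^{9l}$. Give each piece of level $l$ for $M_1$ the mass $p^{-l}$. The total mass is at least $p^{-l_0}$, and the excluded mass is at most $\sum_{l\ge l_0}2p^{-7l}$. So there are uncountably many tame points $x_*$ at which the tower for $M_1$ is infinite. They are rigid points, because the $\lambda_1$ are similarities. At each of them the gauges converge, and give the form $\frac{\nu_*}2\sh$. The values $\nu_*\in\Zp$ are distinct.

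We use the branches of $\nu_i$ given by these gauges close to $1$. They are analytic along the paths from the Gauss point of $\DD'$ to the Gauss points considered below. By analytic continuation they satisfy one irreducible polynomial relation, which involves both variables by \eqref{nonconst}. Discard countably many values of $\nu_*$. Then near $x_*$ the relation reads $\nu_2=g(\nu_1)$, with $g$ analytic at $\nu_*$ and $g'(\nu_*)\ne0$. We may also assume that $g'(\nu_*)=\pm1$ only if $g'$ is constant, and that $\nu_*$ and $g(\nu_*)$ satisfy the non-integrality conditions of Lemma \ref{gap}.

\emph{Step 3: comparing residues.} Let $j$ be large, and take an integer $m\equiv\nu_*\pmod{p^j}$ with $p^j<m<p^{2j}$. In the piece of level $4j$ for $M_1$ with $n=m$, let $\DD_m=\{|\lambda_1-m|\le|p|^{5j}\}$, with Gauss point $\xi$. By tameness, each tower that is infinite at $x_*$ has a non-zero digit on $\DD_m$ at a level between $j/11$ and $j$. So the description in Step 2 applies on $\DD_m$ up to level $6j$, and the gauges converge to those at $x_*$ as $j\to\infty$.

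Summing residues in $\DD_m$ is a bounded functional on rational functions for the norm at $\xi$. It extends to a functional $\mathrm{Res}$ on the completed residue field, which kills functions analytic on $\DD_m$. Put $\beta_i=b_i^+b_i^-$ at level $4j$. Then $|\beta_1|\le|p|^{8am}$, and at $\xi$ we have
\[
\nu_1=m+\sqrt{(\lambda_1-m)^2+4\beta_1}+O(\tau_{4j})=\lambda_1+\frac{2\beta_1}{\lambda_1-m}+O(|p|^{16am-Cj}).
\]
By Lemma \ref{gap}, applied at the zero of $\lambda_1-m$,
\begin{equation}\label{res}
\mathrm{Res}\,g(\nu_1)=\big(2g'(\nu_*)\gamma_1/\lambda_1'+o(1)\big)\,w_m ,
\end{equation}
where $\lambda_1'$ is the derivative at that zero. This has valuation $10am+O(j)$.

In particular $\nu_2$ is not analytic on $\DD_m$. So the tower for $M_2$ is also infinite at $x_*$, and $\DD_m$ lies in a piece of level $4j$ for $M_2$, with index $n$ say. We have $|n|_\infty\ge p^{j/11}/2$. Expand $\nu_2$ in the same way. Its residue would be too small unless $\lambda_2-n$ has a zero on $\DD_m$ and $|n|_\infty\le p^{3j}$. So Lemma \ref{gap} applies to $M_2$ as well, after exchanging the basis vectors if $n<0$. Comparing valuations with \eqref{res}, and values at $\xi$, gives
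\begin{equation}\label{match}
|n|_\infty=m+O(j),\qquad |g(m)-n|\le C|p|^{5j}.
\end{equation}

\emph{Step 4: conclusion.} There are about $p^j$ choices of $m$. So two of them give the same sign of $n$ and the same value of $|n|_\infty-m$. They are at distance at least $|p|^{2j}$, so \eqref{match} shows that $g'(\nu_*)=\pm1$. Hence $g(z)=\pm z+e$. By \eqref{match} again, for every large $j$ the constant $e$ is within $C|p|^{5j}$ of an integer of size $O(j)$. Thus $e\in\Z$.

Exchange the basis vectors of $M_2$ if necessary, and multiply one of them by a power of $u$, to arrange that $g(z)=z$. Then $n=m$ and $\lambda_2'/\lambda_1'\to1$. Comparing \eqref{res} with its analogue for $\nu_2$ gives $\gamma_1=\gamma_2$. By Lemma \ref{gap}(1), the two adjoint representations of $H$ are isomorphic at $x_*$. There are infinitely many such $x_*$, so the characters agree on $\cC_\kappa$.
\end{proof}

\subsection{The determinant method}

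We now prove Theorem \ref{local}. By Proposition \ref{degenerate} and (c), almost every $\kappa_0\in D\cap\Zp$ has three properties: it is Diophantine, its fibre is non-degenerate for both families, and the two characters of $H$ do not agree on its fibre. We show that such a $\kappa_0$ is good. By Lemmas \ref{integer} and \ref{spread} and compactness, it suffices to count points in a small bidisc about a classical point of $\cC_{\kappa_0}\cap\cS_1\cap\cS_2$.

Put $\eta=\varepsilon/10$, and assume $p^\eta\ge2$. Let $I$ be the number of monomials of degree at most $d$ in two variables, and choose $d$ with $\eta(I/8-1)>d+1$. Let $W$ be the Wronskian, with respect to $\partial$, of these monomials in $\nu_1,\nu_2$. Up to sign, it is unchanged when $\nu_i$ is replaced by $\pm\nu_i$ plus a constant. So for large $r$, the function $f=W^2(q_1q_2)^r$ is a polynomial in the $q_i$ and their derivatives. By Proposition \ref{indep} and \eqref{nonconst}, it is non-zero on the fibre over $\kappa_0$. Shrink the bidisc so that Lemma \ref{quasi}(2) applies on all its fibres.

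Let $k$ be large. Choose $t$ with $k^\eta\le p^t<pk^\eta$, and put $\rho=|p|^t$.

\begin{lemma}
The points of $Z_k$ in the bidisc are covered by $O(k^{4\eta})$ discs of radius $\rho^2$.
\end{lemma}

\begin{proof}
There are $O(p^t)$ pieces of level $t+1$ for $M_1$. Rescale one of them to the unit disc, and let $g=\Delta_{1,t}$ and $m=5^t$. Then $g$ has degree at most $m$ and at most $m$ critical points. Its values on $Z_k$ are within $\tau_t$ of $\Zp$. Let $\delta(x)$ be the distance from $x$ to the set consisting of $0$ and the critical points. The points with $\delta(x)\le\rho^2$ lie in $m+1$ discs of radius $\rho^2$.

For any other $x\in Z_k$, let $x_0$ be a nearest point of that set, and write $g(x+z)=\sum a_iz^i$. Then $|ia_i|\delta(x)^{i-1}\le|a_1|$. So $g$ is a similarity on the disc $B_x$ of radius $|p|\delta(x)$ about $x$. The radius $r_x$ of its image satisfies
\[
r_x\ge|g(x)-g(x_0)|/mp,\qquad r_x\ge|p|^{Ctm}>\tau_t .
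\]
For each $x_0$, choose $O(tm^2)$ points of $\Zp$ such that every $z\in\Zp$ is within $\max(|z-g(x_0)|/mp,\,|p|^{Ctm})$ of one of them. Each $B_x$ contains a preimage of one of these points. The discs $B_x$ are disjoint or equal, so there are $O(tm^4)$ of them. Since $g$ is a similarity on $B_x$, the set $Z_k\cap B_x$ is covered by $O(\rho^{-2})$ discs of radius $\rho^2$. The total is $O(t5^{4t}p^{3t})=O(p^{4t})$.
\end{proof}

Fix one of these discs, containing a point of $Z_k$. The concentric disc of radius $\rho$ lies in $U_{1,h}\cap U_{2,h}$, where $h=\lfloor t/2\rfloor$. By Lemma \ref{integer}, at each point of $Z_k$ the pair $(s_{1,h},s_{2,h})$ is within $\tau_h$ of a pair of integers $(j_1,j_2)$ of size $O(k)$.

Take $I$ points of $Z_k$ in the small disc, and form the determinant of the $I$ monomials in $(j_1,j_2)$. It is an integer of size $O(k^{dI})$. Each monomial in $s_{1,h},s_{2,h}$ is one of $1,s_{1,h},s_{2,h},s_{1,h}s_{2,h}$, times an analytic function bounded by $1$ on the large disc. Expanding these functions in Taylor series shows that the determinant has $p$-adic size at most $\max(\rho^{I^2/8-I},\tau_h)$. By the choice of $d$, it vanishes. Hence there is a primitive polynomial $Q\in\Z[X_1,X_2]$ of degree at most $d$ that vanishes at all the pairs $(j_1,j_2)$ from the small disc.

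Suppose that $10^t$ of these points have different digit sequences for $M_1$. By Lemma \ref{integer} and Proposition \ref{tower}(4), their mutual distances are at least $ck^{-2}$. The function $\prod Q(\pm s_{1,h},\pm s_{2,h})$ is analytic and bounded by $1$ on the large disc, and has size at most $\tau_h$ at these points. By \eqref{interp}, it has size at most $\rho^{10^t}$ at the Gauss point $\xi$ of the small disc. So one of its four factors has size at most $\rho^{10^t/4}$.

The polynomial $Q$ has a unit coefficient, so we may use this factor as a column of the Wronskian. The operator $\partial$ has norm $\rho^{-2}$ at $\xi$, also after adjoining square roots. Therefore $f^{(h)}$ has valuation at least $10^t$ at $\xi$, and so does $f$, by Lemma \ref{quasi}(1). But Lemma \ref{quasi}(2) bounds this valuation by $C3^{2t}$. This is a contradiction.

So fewer than $10^t\le Ck^\eta$ digit sequences occur in each small disc. Each has at most $\log_pk+C$ non-zero digits. By (P1) and Lemma \ref{spread}, it belongs to $O(k^{\log2/\log p})=O(k^\eta)$ points. In all there are $O(k^{6\eta})$ points. Thus $\kappa_0$ is good, and Theorem \ref{local} is proved.\qed

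\section{Bianchi modular forms}\label{s3}

\subsection{Completed cohomology}\label{cc}

After twisting by powers of the norm, the members of $\bigcup_k\cF_k(\fn)$ have finitely many central characters. We fix one of them, and with it the parity of $k$. Let $p\ge5$ be a prime, coprime to $\fn$, that splits as $\fp\bar\fp$. Let $\Pi$ be the part of the completed cohomology $\widetilde H^1$, of tame level $K_1(\fn)$, with the corresponding central character at $p$. It is an admissible unitary Banach representation of $G_1\times G_2$, where $G_i=\GL_2(\Qp)$. Write $W_k$ for $\Sym^k$, twisted by the appropriate power of the determinant.

For $k,k'>0$, Emerton's spectral sequence \cite[Cor.~2.2.18]{Em1} identifies the locally $W_k\boxtimes W_{k'}$-algebraic vectors of $\Pi$ with classical $H^1$. For $k\ne k'$ there is no cuspidal cohomology \cite{Har}, and the boundary cohomology is bounded in terms of the level. A module of positive rank over the Iwasawa algebra of $\SL_2(\Zp)$ has unbounded algebraic multiplicities. So for $K\subset G_1$ compact open and $k>0$,
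\begin{equation}\label{torsion}
\text{the dual of $\Hom_K(W_k,\Pi)$ is a torsion Iwasawa module for $\SL_2(\Zp)\subset G_2$.}
\end{equation}

We use the following results from the $p$-adic Langlands correspondence, with the usual normalising twist understood.
\begin{enumerate}
\item[(L1)] Each block of locally admissible representations of $\GL_2(\Qp)$ with a central character is anti-equivalent to the compact modules over the endomorphism ring of a projective object $\mathcal P$. This ring is finite over its centre, which is a pseudo-deformation ring of $G$ with fixed determinant \cite{Pas}.
\item[(L2)] An irreducible point $V$ of the centre supports a unique irreducible Banach representation $\Pi(V)$. A reducible point supports only subquotients of unitary principal series \cite{Pas}. All of these have infinitesimal character given by the Sen weights \cite{Dos}.
\item[(L3)] Let $\pi_p$ be generic and unramified. The centre acts on the universal unitary completion of $W_k\otimes\pi_p$ through the trace of a crystalline representation $V$. Its weights differ by $k+1$, and the ratio of its Frobenius eigenvalues is that of the Satake parameters. Conversely, if $V$ is irreducible and crystalline with these weights, and the ratio is not $p^{\pm1}$, then $\Hom_{\GL_2(\Zp)}(W_k,\Pi(V))\ne0$ \cite{BB,BE,Pas2}.
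\end{enumerate}

By admissibility, finitely many blocks occur in $\Pi$ for each $G_i$. Let $\mathbf R=\mathbf R_1\widehat\otimes\mathbf R_2$ be the completed tensor product of their centres, a Noetherian semi-local ring. Apply $\Hom_{G_1}(\mathcal P_1,-)$ and then $\Hom_{G_2}(\mathcal P_2,-)$ to the dual of the unit ball of $\Pi$, and call the result $\mathbf m$. By (L1), admissibility and Nakayama's lemma, $\mathbf m$ is a finite $\mathbf R$-module. Let $X$ be its support in the generic fibre of $\mathbf R$.

The two functors are exact and faithful. So for $y=(y_1,y_2)\in X$, the eigenspace $\Pi[y]$ is non-zero, and by (L1) it contains an irreducible representation of $G_1$ supported at $y_1$. Moreover, the length of $\Pi[y]$ is bounded by the number of generators of $\mathbf m$.

The multiplicity space of $\pi\in\cF_k(\fn)$ is finite-dimensional and stable under $\mathbf R$. An eigenvector in it gives a point $y(\pi)\in X$, described by (L3). Each point arises from boundedly many $\pi$.

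\begin{lemma}\label{affinoid}
The points $y(\pi)$ lie in an affinoid subdomain of $X$.
\end{lemma}

\begin{proof}
The first congruence subgroup of $\GL_2(\Zp)^2$ acts trivially modulo $p$ on the standard lattice in $W_k\boxtimes W_k$. So $\Pi[y(\pi)]$ contains a vector of norm one that is fixed by this group modulo $p$. The fixed vectors in the unit ball of $\Pi$ modulo $p$ form a finite module. It is killed by the $r$th power of the radical of $\mathbf R$, for some $r$. Thus every element of the radical has size at most $|p|^{1/r}$ at every $y(\pi)$.
\end{proof}

\subsection{There are no crystalline curves}

\begin{proposition}\label{nocurve}
Let $k$ be large and $L/\Qp$ finite. There are only countably many $y\in X(L)$ such that the Sen weights of both $y_i$ differ by $k+1$, and $y_1$ is either reducible, or crystalline with ratio of Frobenius eigenvalues different from $p^{\pm1}$. The same holds with the indices exchanged.
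\end{proposition}

\begin{proof}
Suppose not. We first find an admissible representation $N$ of $G_2$, with an action of $\mathbf R$ and with torsion dual, such that $N[y]\ne0$ for uncountably many of these $y$. If uncountably many of the $y_1$ are irreducible, take $N=\Hom_{\GL_2(\Zp)}(W_k,\Pi)$, and use (L3) and \eqref{torsion}.

Otherwise, let $\mathrm{Ord}\,\Pi$ be the ordinary part for the Borel subgroup of $G_1$. It is admissible for $T\times G_2$, where $T$ is the torus \cite{Em2}. Let $N_\chi$ be its eigenspace for a character $\chi$ of $T(\Zp)$. By (L2) and the adjunction with parabolic induction, $N_\chi[y]\ne0$ for some $\chi$ whose derivative is determined by $k$, up to the Weyl group. One $\chi$ serves for uncountably many $y$. For regular dominant algebraic $\chi'$, the same adjunction embeds $N_{\chi'}$ in a space as in \eqref{torsion}. Such $\chi'$ meet every component of weight space, so the dual of $\mathrm{Ord}\,\Pi$ is torsion. Hence $N_\chi$ has torsion dual for all but finitely many $\chi$. As $k$ is large, we may take $N=N_\chi$.

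By (L2), each non-zero $N[y]$ contains a locally analytic vector with the infinitesimal character of $W_k$. Let $\Lambda_n$ be the rational Iwasawa algebra of the $n$th congruence subgroup of $\SL_2(\Zp)$, with $n\ge2$. Let $\mathcal U_n$ be the quotient of the corresponding affinoid enveloping algebra by this infinitesimal character, and put $\mathcal N=\mathcal U_n\otimes_{\Lambda_n}N^\vee$. An analytic vector in $N[y]$ gives a non-zero functional on $\mathcal N/y\mathcal N$ when $n$ is large. So for some $n$, infinitely many of the quotients $\mathcal N/y\mathcal N$ are non-zero. The module $\mathcal N$ surjects onto any finite direct sum of them.

The map $\Lambda_n\to\mathcal U_n$ is injective \cite[Thm.~5.4]{AW}. So $\mathcal N$ is a quotient of a finite sum of modules $\mathcal U_n/\mathcal U_n\delta$ with $\delta\ne0$. The unit ball of $\mathcal U_n$ reduces to the coordinate ring of the nilpotent cone, a two-dimensional domain. Hence the reduction of a lattice in $\mathcal N$ has support of dimension at most one. Multiplicities along curves are additive, so only finitely many $\mathcal N/y\mathcal N$ are infinite-dimensional. The others are sums of copies of $W_k$, and $\Hom(\mathcal N,W_k)$ is finite-dimensional. This is a contradiction.
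\end{proof}

\subsection{Proof of the main theorem}

\begin{proposition}\label{oneprime}
Suppose $p$ is sufficiently large in terms of $\varepsilon$. For $k$ outside a set of density zero, there are $O(k^\varepsilon)$ representations $\pi\in\cF_k(\fn)$ with $\mathrm{Ad}\,\pi_\fp\not\cong\mathrm{Ad}\,\pi_{\bar\fp}$.
\end{proposition}

\begin{proof}
It suffices to count the points $(y(\pi),k+1)$ for such $\pi$. By Lemma \ref{affinoid} they lie in an affinoid. Write $\kappa$ for the last coordinate. Let $Y_0$ be an irreducible component of their Zariski closure. By Noetherian induction, we may discard any proper closed subset of $Y_0$. We may also assume that $\dim Y_0\ge2$ and that $\kappa$ is non-constant.

By \cite[Lem.~7.8.11]{BCh} and resolution of singularities, there is a proper, generically finite map $Y\to Y_0$, with $Y$ smooth and irreducible, over which the two pseudo-characters are the traces of families $V_1,V_2$. Their determinants are constant and agree on inertia. Lift our points to points where the map is quasi-finite. By density, the Sen weights of each $V_i$ differ by $\pm\kappa$. We check the hypotheses of Theorem \ref{local}.

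If $V_i$ were reducible everywhere, the fibres of $\kappa$ would contradict Proposition \ref{nocurve}. So we may assume that both $V_i$ are absolutely irreducible at our points. Let $x_1,x_2$ be the ratios of the Satake parameters of $\pi$ at $\fp$ and $\bar\fp$. They have complex absolute value $1$, by the Ramanujan conjecture for Bianchi forms \cite{BCGNT}. This gives (a). The crystalline locus in a fibre is Zariski-closed \cite{BC}, so (b) follows from Proposition \ref{nocurve}.

Next we bound $\dim Y$. At one of our points $V_1$ is irreducible, so its deformation space with fixed determinant is smooth of dimension three. The crystalline deformations of the same weight form a smooth curve in it \cite{Kis}. So they are cut out by two equations, and (b) gives $\dim Y\le2$.

Suppose (c) fails. Then each irreducible constituent of $\ad V_1$ is a twist of a constituent of $\ad V_2$ by a character of $G/H$, and conversely. These characters are crystalline, and so are powers of the cyclotomic character. Hence $\{x_1^{\pm1},1\}$ and $\{x_2^{\pm1},1\}$ agree up to powers of $p$. Taking absolute values gives $x_1=x_2^{\pm1}$, contrary to the choice of $\pi$.

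Finally, $Y$ is a finite union of affinoids, and we apply Theorem \ref{local} to each of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Carry out the construction of \S\ref{cc} at an auxiliary split prime $\ell$. Consider the Hecke operators
\[
T_\fp^2S_\fp^{-1}-T_{\bar\fp}^2S_{\bar\fp}^{-1},
\]
where $p\nmid\ell\fn$ runs over the split primes to which Proposition \ref{oneprime} applies with exponent $\varepsilon/2$. Such an operator kills $\pi$ exactly when $\mathrm{Ad}\,\pi_\fp\cong\mathrm{Ad}\,\pi_{\bar\fp}$. These operators span a submodule of the finite $\mathbf R$-module $\mathrm{End}_{\mathbf R}(\mathbf m)$. So finitely many of them generate it.

If $\pi$ is killed by these generators, it is killed by all the operators. Then $\mathrm{Ad}\,\pi$ and $\mathrm{Ad}\,\pi^\sigma$ agree at almost all places, the inert places being automatic. By \cite[Thm.~4.1.2]{Ram}, $\pi^\sigma$ is a twist of $\pi$.

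Thus every genuine $\pi$ is counted by Proposition \ref{oneprime} at one of finitely many primes. Outside a set of density zero there are therefore $O(k^{\varepsilon/2})$ genuine representations, and this is at most $k^\varepsilon$ for large $k$.
\end{proof}

\end{document}
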